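\documentclass[oneside,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Claim}[Th]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\def\id{\mathrm{id}}
\def\N{\mathbf N}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\cI{\mathcal I}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\a{\alpha}
\def\b{\beta}
\def\g{\gamma}
\def\s{\sigma}
\def\f{\varphi}
\def\eps{\varepsilon}
\def\inv{^{-1}}
\def\wQ{\widetilde Q}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Automorphisms of $\Out R$]
{The hyperfinite II$_1$ factor: automorphisms of the outer automorphism group}
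\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L40 (20F28, 03E15, 46L36)}

\begin{abstract}
We determine the automorphisms of Connes's simple group $\Out R,$ where
$R$ is the hyperfinite II$_1$ factor. With no continuity or measurability
assumed, each of them is induced by a linear or conjugate-linear
automorphism of the hyperfinite II$_\infty$ factor. It follows that
$\Out(\Out R)\cong\R_+^*\times\Z/2,$ and that the automorphism tower of
$\Out R$ terminates after one step.
\end{abstract}

\maketitle

\section*{Introduction}

Schreier and Ulam \cite{SU} proved in 1937 that all automorphisms of the
symmetric group $\Sym\N$ are inner. Dye \cite{Dye} found a counterpart for
operator algebras: an automorphism of the unitary group of a II$_1$ factor
comes, up to a character, from a linear or conjugate-linear automorphism
of the factor. The problem changes when a group is divided by a dense
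normal subgroup, since the quotient has no useful topology and no evident
object to act on. Alperin, Covington and Macpherson \cite{ACM} showed that
$\Sym\N$ modulo the finitary permutations has infinite cyclic outer
automorphism group, generated by the shift. For the Calkin algebra, the
existence of outer automorphisms is independent of ZFC, by the theorems of
Phillips and Weaver and of Farah; see the survey \cite{FGVV}.

Let $R$ be the hyperfinite II$_1$ factor. Its outer automorphism group
$\Out R=\Aut R/\Inn R$ is a basic example of such a quotient. Connes
\cite{Co75} classified its conjugacy classes and proved that it is simple.
For the Cuntz algebras, Conti \cite{Conti} has recently proved that
$\Out\mathcal O_n$ is simple, and Aiello \cite{Aiello} that the abstract
group $\Aut\mathcal O_n$ determines $n$; the latter proof begins by
recovering the inner automorphisms, which are absent from the quotient.
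We know of no earlier description of the automorphisms of $\Out R.$

Let $R^\infty=R\otimes B(\ell^2)$ be the hyperfinite II$_\infty$ factor,
and let $\Out^\pm R^\infty$ be the group of its linear and
conjugate-linear $*$-automorphisms modulo the inner ones. This group
contains $\Out R$ as a normal subgroup. Our main result
(Theorem \ref{Main}) is that conjugation gives an isomorphism
$$
\Out^\pm R^\infty\cong\Aut(\Out R),\qquad\text{whence}\qquad
\Out(\Out R)\cong\R_+^*\times\Z/2 .
$$
The factor $\R_+^*$ is the fundamental group of $R,$ which thus plays the
part of the shift in \cite{ACM}. In contrast with the case of the Calkin
algebra, the answer is obtained in ZFC.

We correct a given automorphism step by step until it fixes a generating
set, using subgroups that are definable with parameters. This is the usual
scheme in proofs of completeness of automorphism groups, as in \cite{To}.
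Finding first a measurable lifting and then an algebraic one is customary
in the rigidity theory of quotient structures \cite{Ve,FGVV}.
Definable sets serve us also as the source of measurability, in the manner
of Kallman \cite{Ka}, and only one kind of them is needed. Call a subset of
a finite power of $\Out R$ {\it definable} if it is obtained from solution
sets of group equations, with coefficients in $\Out R,$ by countable
intersections and projections.

\begin{Prop} \label{Definable}
If $D\subseteq\Out R$ is definable and $\Phi\in\Aut(\Out R),$ then the
preimage of $\Phi(D)$ in the Polish group $\Aut R$ is analytic.
\end{Prop}

Indeed, $\Phi(D)$ is defined in the same way as $D,$ with other
coefficients. An equation lifts to a Borel condition, because $\Inn R$ is
Borel in $\Aut R,$ and analytic sets are closed under countable
intersections and projections.

Here is the plan of the paper. Let $\Phi\in\Aut(\Out R).$
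Section 1 studies the subgroups of $\Out R$ that come from tensor factors
of $R.$ In Section 2 we find a definable copy of $\Aut R$ inside $\Out R,$
by Popa's deformation argument \cite{Po}, and deduce that the graph of
$\Phi$ is analytic. In Section 3 a category argument turns $\Phi$ into an
automorphism of the projective unitary group of the central sequence
algebra. This is used in Section 4 to show that $\Phi$ is a conjugation on
the subgroup of each tensor factor. Section 5 glues these conjugations
together, and it is there that trace-scaling automorphisms appear.

\section{Subgroups coming from tensor factors}

Throughout, $R=\bigotimes_{i\in\N}M_2(\mathbf C),$ with trace $\tau$ and
norm $\|\cdot\|_2.$ For $T\subseteq\N$ we write $R_T$ for the product over
$T,$ and $T^c$ for $\N\setminus T.$ A {\it moiety} is an infinite subset
with infinite complement. Put
$$
A=\Aut R,\qquad \cI=\Inn R,\qquad Q=A/\cI,\qquad \wQ=\Out^\pm R^\infty .
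$$
The class of $\a\in A$ in $Q$ is $[\a].$ The group $A$ is Polish in the
topology of pointwise $\|\cdot\|_2$-convergence. For unitaries $u,v$ let
$d(u,v)=\min_{|z|=1}\|u-zv\|_2.$ This is a complete separable bi-invariant
metric on $\cI,$ and the inclusion of $(\cI,d)$ in $A$ is continuous.

The map $\a\mapsto\a\otimes\id$ identifies $Q$ with the classes of linear
trace-preserving automorphisms of $R^\infty.$ Likewise $\Out^\pm R$ is the
group of all trace-preserving classes. Since the fundamental group of $R$ is
$\R_+^*$ \cite{MvN}, the scaling factor of the trace and the type (linear or
conjugate-linear) give an exact sequence
\begin{equation} \label{Exact}
1\to Q\to\wQ\to\R_+^*\times\Z/2\to1 .
\end{equation}

Let $H_T$ be the image in $Q$ of $\Aut R_T\otimes\id.$ The group $\Sym T$
acts on $R_T$ by permuting the factors, and we use the same symbol for its
image in $H_T.$ The subgroups $H_T,$ where $T$ is a moiety, are conjugate
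under $\Sym\N.$

The next proposition lists the known facts that are used most often.

\begin{Prop} \label{Facts}
{\em (i)} The groups $Q$ and $\cI$ are simple and non-abelian.

{\em (ii)} A tensor product of automorphisms of two factors is inner only
if both are inner. Hence $H_T\cap H_{T^c}=1,$ and $H_T\cong Q$ for infinite
$T.$

{\em (iii)} If a map from a Polish space to $\cI$ is Baire measurable as a
map to $A,$ then it is $d$-continuous on a dense $G_\delta$ set.
\end{Prop}

\begin{proof}
(i) is proved in \cite{Co75} and \cite{dlH}, and (ii) is standard. By the
Lusin--Souslin theorem, Borel subsets of $(\cI,d)$ are Borel in $A.$ So the
map in (iii) is Baire measurable for $d,$ and \cite[8.38]{Ke} applies.
\end{proof}

Let $X_i,Z_i$ be the usual anticommuting symmetries (self-adjoint
unitaries) generating the $i$-th copy of $M_2(\mathbf C).$ The {\it Pauli
group} $\cP_T$ is generated by the scalar $\sqrt{-1}$ and the $X_i,Z_i$ with
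$i\in T.$ It spans a dense subalgebra of $R_T,$ and its image $V_T$ in $\cI$
is an elementary abelian $2$-group. The infinite products
$\bigotimes_{i\in T}\Ad g_i,$ where $g_i\in\cP_{\{i\}},$ form an elementary
abelian $2$-group as well; let $P_T$ be its image in $H_T.$

\begin{Lem} \label{Intertwine}
Let $T$ be infinite, $T'$ a cofinite subset of $T,$ and $\a,\b\in A.$ If
$\|\a(g)-\b(g)\|_2\le1/2$ for all $g\in\cP_{T'},$ then
$[\a\inv\b]\in H_{T^c}.$
\end{Lem}

\begin{proof}
We may assume that $\a=\id.$ Let $y$ be the element of least norm in the
$\|\cdot\|_2$-closed convex hull of $\{\b(g)g^*:g\in\cP_{T'}\}.$ Then
$\|y-1\|_2\le1/2$ and $\b(x)y=yx$ for $x\in R_{T'}.$ The polar part $v\ne0$
of $y$ satisfies the same relation. Moreover $v^*v$ lies in the factor
$D=R_{\N\setminus T'},$ and $vv^*$ in $\b(D).$ After cutting $v$ by a
projection of $D,$ we have $\tau(v^*v)=1/k$ for an integer $k.$ Choose
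partial isometries $a_1,\dots,a_k\in D$ and $b_1,\dots,b_k\in\b(D)$ with
$a_j^*a_j=v^*v,$ $b_j^*b_j=vv^*$ and $\sum a_ja_j^*=\sum b_jb_j^*=1.$ Then
$u=\sum b_jva_j^*$ is a unitary, and $\Ad u^*\circ\b$ fixes $R_{T'}$
pointwise. As $R_{T\setminus T'}$ is a matrix algebra, a further
perturbation by a unitary of $D$ fixes all of $R_T.$
\end{proof}

We say that $\b\in A$ {\it fixes the tail} of $T$ if
$$
\sup\{d(\b(g),g):g\in\cP_{T\cap[n,\infty)}\}\to0\qquad(n\to\infty).
$$

\begin{Lem} \label{Tail}
Let $T$ be infinite. Then $\b$ fixes the tail of $T$ if and only if
$[\b]\in P_T\times H_{T^c}.$
\end{Lem}

\begin{proof}
Sufficiency is clear. Conversely, put $\delta=1/100$ and choose a cofinite
$T'\subseteq T$ with $d(\b(g),g)<\delta$ on $\cP_{T'}.$ If
$\|\b(g)-zg\|_2<\delta$ and $|z|=1,$ then $|z^2-1|\le2\delta,$ because
$\b(g)^2=g^2=\pm1.$ So there is a sign $\chi(g)$ with
$\|\b(g)-\chi(g)g\|_2\le3\delta.$ Since
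$|\chi(gh)-\chi(g)\chi(h)|\le9\delta,$ the function $\chi$ is a character,
and it is trivial on scalars. Hence some $p=\bigotimes_{i\in T'}\Ad g_i$
satisfies $p(g)=\chi(g)g$ on $\cP_{T'}.$ Apply Lemma \ref{Intertwine} to $p$
and $\b.$
\end{proof}

\begin{Prop} \label{Centralizer}
{\em (i)} For infinite $T,$ the centralizer of $H_T$ in $\Out^\pm R$ is
$H_{T^c}.$

{\em (ii)} The centralizer of $Q$ in $\wQ$ is trivial.
\end{Prop}

\begin{proof}
(i) Let $\b$ be a linear or conjugate-linear automorphism whose class
centralizes $H_T.$ Let $F_1,F_2,\dots$ be disjoint finite subsets of $T,$
and let $u_k\in R_{F_k}$ be unitaries with $u_k^4=1.$ We claim that
\begin{equation} \label{CT}
d(\b(u_k),u_k)\to0 .
\end{equation}
For $x\in(\Z/4)^\N$ put $p_x=\bigotimes_k\Ad u_k^{x_k}$ and
$c(x)=\b p_x\b\inv p_x\inv\in\cI.$ Let $e_k$ be the $k$-th unit vector.
By Proposition \ref{Facts} (iii) there is an $x$ such that
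$c(x+e_k)\to c(x)$ in the metric $d.$ Now
$$
c(x+e_k)=\Ad\b(u_k)\circ c(x)\circ\Ad u_k^*,
$$
and $u_k$ asymptotically commutes with every element of $R.$ This gives
(\ref{CT}).

The uniformly continuous function $u\mapsto\tau(u)^2\,\overline{\tau(u^2)}$
is unchanged when $u$ is multiplied by a scalar of modulus one, and its value
at $\mathrm{diag}(1,1,1,\sqrt{-1})$ is not real. Taking copies of this
matrix for the $u_k,$ we see that $\b$ is linear. Taking elements of $\cP_T,$
we see that $\b$ fixes the tail of $T.$ Thus $[\b]=ph$ with $p\in P_T$ and
$h\in H_{T^c}.$ The element $p$ is central in $H_T,$ so $p=1.$

(ii) Let the class of $\b$ centralize $Q.$ Choose $\b'$ of the same type,
scaling the trace by the inverse factor. Then $\b\otimes\b'$ defines an
element of $\Out^\pm(R\otimes R)$ that centralizes $\Out R\otimes\id.$ By
(i) it is linear and equal to some $\id\otimes\g$ modulo inner automorphisms.
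By Proposition \ref{Facts} (ii), $\b$ is inner.
\end{proof}

Fix a free ultrafilter $\omega$ on $\N,$ and let $R_\omega=R'\cap R^\omega$
be the central sequence algebra.

\begin{Lem} \label{Pairs}
Let $(x_n),(z_n)$ be sequences of unitaries that represent anticommuting
symmetries of $R_\omega,$ and let $(m_k)$ be any sequence of integers. There
are a moiety $S=\{s_1<s_2<\dots\}$ with $s_k\ge m_k,$ a moiety $T,$ and
$\b\in(\Aut R_T\otimes\id)\cdot\Sym\N$ such that
$$
\|\b(X_{s_k})-x_{s_k}\|_2+\|\b(Z_{s_k})-z_{s_k}\|_2<2^{-k}\qquad(k\ge1).
$$
\end{Lem}

\begin{proof}
For each $l$ the two symmetries lie in $(R_{[l,\infty)})^\omega.$ Matrix
units lift from ultrapowers of II$_1$ factors. So for $\omega$-most $n$ the
pair $(x_n,z_n)$ is as close as we wish to a pair of anticommuting
symmetries of $R_{[l,\infty)}.$ Such a pair is conjugate to $(X_l,Z_l)$ by a
unitary of $R_{[l,\infty)},$ which can be approximated by a unitary of $R_J$
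for a finite interval $J$ with $\min J=l.$

We can therefore choose inductively $s_k\ge\max(m_k,s_{k-1}+2),$ finite
intervals $J_k$ separated by gaps, and unitaries $u_k\in R_{J_k}$ such that
$\Ad u_k$ takes $(X_{\min J_k},Z_{\min J_k})$ to within $2^{-k}$ of
$(x_{s_k},z_{s_k}).$ Let $\s\in\Sym\N$ send each $s_k$ to $\min J_k.$ Put
$T=\bigcup J_k$ and $\b=(\bigotimes_k\Ad u_k)\circ\s.$
\end{proof}

Fix a partition $\N=N_1\cup N_2\cup N_3$ into three infinite sets. We
abbreviate $H_{N_i}$ to $H_i$ and $H_{N_i\cup N_j}$ to $H_{ij}.$

\begin{Prop} \label{Generation}
The subgroups $H_{12}$ and $H_{23}$ generate $Q.$
\end{Prop}

\begin{proof}
The groups $\Sym(N_1\cup N_2)$ and $\Sym(N_2\cup N_3)$ generate $\Sym\N$
\cite{DNT}. So $\langle H_{12},H_{23}\rangle$ contains $\Sym\N,$ and hence
$H_T$ for every moiety $T.$ Given $\a\in A,$ apply Lemma \ref{Pairs} to
$x_n=\a(X_n),$ $z_n=\a(Z_n).$ For $g\in\cP_{S\setminus\{s_1\}}$ we get
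$\|\a(g)-\b(g)\|_2\le\sum_{k\ge2}2^{-k}=1/2.$ By Lemma \ref{Intertwine},
$[\a]\in[\b]H_{S^c}.$
\end{proof}

\section{A definable copy of $\Aut R$}

We begin with the standard mixing property of permutation actions.

\begin{Claim} \label{Mixing}
Let a countable group $\Gamma$ act on a set $\Omega$ without finite orbits,
and let $M=B^{\otimes\Omega}$ for a finite factor $B.$ Then every
finite-dimensional $\Gamma$-invariant subspace of $L^1(M)$ consists of
scalars. If $\Gamma$ acts trivially on a finite factor $D,$ then all its
eigenvectors in $D\otimes M$ lie in $D.$
\end{Claim}

\begin{proof}
By Neumann's lemma there are $g_n\in\Gamma$ that eventually move each finite
subset of $\Omega$ off itself. Then $g_n(x)\to\tau(x)1$ weakly for
$x\in L^1(M).$ In a finite-dimensional subspace the convergence is in norm,
and the action is isometric, so $x=\tau(x)1.$ For the second assertion apply
the first to the slices of an eigenvector by normal functionals on $D.$
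\end{proof}

In this section we identify $\N$ with $N_0\times\Omega,$ where $N_0$ is
infinite and $\Omega$ is the disjoint union of two copies
$\Omega_1,\Omega_2$ of the rational projective plane. Thus
$R=B^{\otimes\Omega}$ with $B=R_{N_0}.$ The group
$\Gamma=\mathrm{SL}_3(\Z)\times\mathrm{SL}_3(\Z)$ has property (T). Its
$j$-th factor acts transitively on $\Omega_j$ and trivially on the other
copy. The stabilizer of a point $y$ has no finite orbits in
$\Omega\setminus\{y\},$ as one sees using transvections. We write $\s_g$ for
the resulting action on $R,$ and regard $\Gamma$ as a subgroup of $\Sym\N.$

The proof of the following proposition is Popa's argument for the vanishing
of cohomology of Bernoulli actions \cite{Po}.

\begin{Prop} \label{Bernoulli}
The map
$(\a_1,\a_2)\mapsto[\a_1^{\otimes\Omega_1}\otimes\a_2^{\otimes\Omega_2}]$
is an isomorphism of $\Aut B\times\Aut B$ onto the centralizer $C$ of
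$\Gamma$ in $Q.$
\end{Prop}

\begin{proof}
If $\Ad u$ commutes with $\Gamma,$ then $u$ is an eigenvector, and hence a
scalar. So the map is injective.

Let $[\a]\in C,$ and write $\a\s_g\a\inv=\Ad w_g\circ\s_g.$ Then
$w_g\s_g(w_h)$ is a scalar multiple of $w_{gh}.$ Let
$e\in M_2(\mathbf C)\otimes M_2(\mathbf C)$ be the projection onto the
antisymmetric tensors. The automorphisms
$\zeta_t=\bigotimes_{\N}\Ad\exp(\sqrt{-1}\pi te)$ of $R\otimes R$ form a
continuous one-parameter group. They commute with
$\widetilde\s_g=\s_g\otimes\s_g,$ and $\zeta_1$ is the flip. Put
$W^t_g=\zeta_t(w_g\otimes1).$ The scalars cancel in the formula
$$
\xi\mapsto W^0_g\,\widetilde\s_g(\xi)\,(W^t_g)^*,
$$
which therefore defines a unitary representation of $\Gamma$ on
$L^2(R\otimes R).$ For small $t$ the vector $1$ is almost invariant. By
property (T), for some $t=1/m$ there is an invariant vector $\xi\ne0.$ The
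element $\xi\xi^*$ is invariant under
$\Ad W^0_g\circ\widetilde\s_g=(\a\otimes\id)\widetilde\s_g(\a\otimes\id)\inv,$
so it is a scalar by Claim \ref{Mixing}. Thus we may take $\xi$ unitary. The
unitary $\eta=\xi\,\zeta_t(\xi)\cdots\zeta_{(m-1)t}(\xi)$ then satisfies
$$
(w_g\otimes1)\,\widetilde\s_g(\eta)\,(1\otimes w_g^*)=\eta\qquad(g\in\Gamma).
$$

Regard $\eta$ as a Hilbert--Schmidt operator. Its singular subspaces give a
finite-dimensional subspace $K\ne0$ of $L^2(R)$ that is invariant under the
maps $a\mapsto w_g\s_g(a).$ The products $a^*b,$ where $a,b\in K,$ span a
finite-dimensional $\s$-invariant subspace of $L^1(R),$ so they are scalars.
Hence $K$ is spanned by one unitary $u,$ and $w_g\s_g(u)$ is a multiple of
$u.$ This means that $\a'=\Ad u^*\circ\a$ commutes with every $\s_g.$

By Claim \ref{Mixing}, the copy of $B$ at $y\in\Omega$ is the fixed algebra
of the stabilizer of $y.$ So $\a'=\bigotimes_y\a_y,$ and $\a_y$ is constant
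on the orbits $\Omega_1,\Omega_2.$
\end{proof}

Write $C=C_1\times C_2$ accordingly, and put
$\iota(\a)=\a^{\otimes\Omega_1}\otimes\id,$ so that
$C_1=[\iota(\Aut B)].$ Fix $y\in\Omega_1$ and $\pi\in\Sym\Omega$ with
$\pi(\Omega_1)=\Omega_1\setminus\{y\}.$ The automorphism
$\iota(\a)\,\pi\,\iota(\a)\inv\pi\inv$ acts as $\a$ on the copy of $B$ at
$y$ and trivially on the other copies. Hence
\begin{equation} \label{Shift}
H_{N_0\times\{y\}}\subseteq C_1\cdot\pi C_1\pi\inv .
\end{equation}

Let $B_0$ be the union of the algebras $R_F$ for finite $F\subseteq N_0,$ and
call $\Ad u$ {\it finitary} if $u\in B_0.$ Choose a countable set
$\cS\subseteq B_0$ of symmetries of non-zero trace that is
$\|\cdot\|_2$-dense in the set of all symmetries of $B.$ Note that
\begin{equation} \label{Separate}
\text{an automorphism of $B$ commuting with all $\Ad s,$ $s\in\cS,$ is trivial.}
\end{equation}
Indeed, it multiplies each $s$ by a scalar, and preserves $\tau(s).$

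We now describe the elements of $\Aut B$ by means of products of conjugacy
classes, a device going back to van der Waerden \cite{vdW}; compare
\cite{DT}.

\begin{Lem} \label{Coding}
There are conjugacy classes $K_m$ of $\Aut B,$ each containing a finitary
element, and numbers $r_m>0$ with the following property. For
$\a,\a'\in\Aut B$ we have $\a'=\a$ if and only if
\begin{equation} \label{Test}
\a'\circ\Ad s\circ{\a'}\inv\circ\Ad s'\in K_mK_m
\end{equation}
for all $s,s'\in\cS$ and $m\ge1$ such that $\|\a(s)-s'\|_2<r_m.$
\end{Lem}

\begin{proof}
Put $\delta=2^{-m}.$ Let $a_m\in B_0$ be a unitary whose eigenvalues
$e^{\pm\sqrt{-1}\delta}$ have spectral projections of trace $(1-\delta)/2$
each, and whose eigenvalues $\pm\sqrt{-1}$ have spectral projections of
trace $\delta/2$ each. Let $K_m$ be the class of $\Ad a_m.$ It contains
$\Ad a$ for every unitary $a$ with the same spectral distribution.

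Let $s_1,s_2$ be symmetries of $B$ and $u=s_1s_2.$ Since $s_1us_1=u^*,$ we
can write $B=M_2(\mathbf C)\otimes D$ so that
$u=\mathrm{diag}(e^{\sqrt{-1}h},e^{-\sqrt{-1}h}),$ where $h\in D$ and
$0\le h\le\pi.$ (The eigenspaces of $u$ for $\pm1$ are divided into
equivalent halves.) Choose $r_m\le\delta$ so small that
$\|s_1-s_2\|_2<r_m$ forces the spectral projection of $h$ for
$(2\delta,\pi]$ to have trace at most $\delta.$ Enlarge it to a projection
$f$ of trace $\delta$ in a maximal abelian subalgebra of $D$ containing $h.$

For $0<\vartheta\le\pi/2$ and $0\le\psi\le2\vartheta,$ an element of
$\mathrm{SU}(2)$ with eigenvalues $e^{\pm\sqrt{-1}\psi}$ is a product of two
elements with eigenvalues $e^{\pm\sqrt{-1}\vartheta}.$ Apply this measurably
over the abelian subalgebra, with $\vartheta=\delta$ under $1-f$ and
$\vartheta=\pi/2$ under $f.$ We find that $\Ad u\in K_mK_m.$ So $\a'=\a$
satisfies all the conditions (\ref{Test}).

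Conversely, let $\a'$ satisfy them. Given $s$ and $m,$ choose $s'$ with
$\|\a(s)-s'\|_2<r_m.$ Then $d(\a'(s),\a(s))\le2d(a_m,1)+r_m,$ which tends to
$0.$ Hence $\a'=\a$ by (\ref{Separate}).
\end{proof}

\begin{Th} \label{Analytic}
For every $\Phi\in\Aut Q,$ the group
$E=\{(\a,\g)\in A\times A:\Phi[\a]=[\g]\}$ is analytic.
\end{Th}

\begin{proof}
By (\ref{Separate}), $C_1$ is the centralizer in $Q$ of a countable set,
namely $\Gamma$ together with the copies in $C_2$ of the $\Ad s,$ $s\in\cS.$
So $C_1$ is definable. Therefore so is the set $D_{s,s',m}$ of all
$[\iota(\a')]$ such that $\a'$ satisfies (\ref{Test}). By Lemma \ref{Coding},
the equality $\Phi[\iota(\a)]=[\g]$ holds if and only if
$$
[\g]\in\Phi(C_1)\quad\text{and}\quad
\forall s,s',m\ \bigl(\|\a(s)-s'\|_2<r_m\Rightarrow[\g]\in\Phi(D_{s,s',m})\bigr).
$$
As $\iota$ is continuous, Proposition \ref{Definable} shows that the group
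$E_1$ of all such pairs $(\iota(\a),\g)$ is analytic.

By (\ref{Shift}) and Proposition \ref{Generation}, $Q$ is generated by four
conjugates of $C_1.$ Hence $E$ is generated by $\cI\times\cI$ and four
conjugates of $E_1,$ and so it is analytic.
\end{proof}

The same copy of $\Aut B$ gives us a criterion for later use.

\begin{Prop} \label{FixingSym}
Suppose that $\Phi\in\Aut Q$ fixes $\Sym\N$ pointwise. Then on the subgroup
$H_{N_0\times\{y\}}$ it agrees with conjugation by an element of
$\Out^\pm R.$
\end{Prop}

\begin{proof}
Since $\Phi$ fixes $\Gamma,$ it preserves $C.$ It fixes pointwise the copies
of $\Sym N_0$ in $C_1$ and $C_2.$ A transposition of $N_0$ is an inner
automorphism of $B,$ and by Proposition \ref{Facts} (i) its normal closure in
$\Aut B$ is $\Inn B.$ So $\Phi$ preserves both copies of $\Inn B.$ It also
preserves $C_1,$ the centralizer in $C$ of the second copy. Let $\Psi$ be the
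induced automorphism of $\Aut B.$

For finite $F\subseteq N_0,$ the centralizer in $\Inn B$ of the finitary
permutations of $N_0\setminus F$ is the projective unitary group of $R_F,$ by
Claim \ref{Mixing}. Hence $\Psi$ preserves this compact simple Lie group, and
it is continuous there by \cite{vdW}. For $|F|\ge2$ it is thus induced on this
group by a unique linear or conjugate-linear automorphism $\kappa_F$ of $R_F.$
By uniqueness the $\kappa_F$ are compatible, and they extend to a linear or
conjugate-linear automorphism $\kappa$ of $B.$

The automorphism $\a\mapsto\kappa\inv\Psi(\a)\kappa$ of $\Aut B$ fixes all
finitary elements. It therefore preserves the conditions (\ref{Test}), and is
trivial by Lemma \ref{Coding}. So $\Phi$ agrees with conjugation by
$\kappa^{\otimes\Omega}$ on $C_1.$ Both maps fix $\pi,$ and (\ref{Shift})
completes the proof.
\end{proof}

\section{Reconstruction of central sequences}

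In this section limits are taken along $\omega.$ A sequence $(a_n)$ in $\cI$
is {\it central} if $a_n\to\id$ in $A.$ In that case
$d(a_nb,ba_n)\to0$ for all $b\in\cI.$ Let $\cU$ be the group of central
sequences modulo those with $d(a_n,\id)\to0,$ and write $[a_n]$ for the class
of $(a_n).$ Thus $\cU$ is the unitary group of $R_\omega$ modulo scalars, and
$Q$ acts on it by $[\g]\cdot[a_n]=[\g a_n\g\inv].$

``Almost all'' will mean ``all in a comeagre set''. We use the
Kuratowski--Ulam theorem \cite[8.41]{Ke} freely, along with the following
observation.

\smallskip
$(*)$ {\it Let $f$ be a map that is continuous on a dense $G_\delta$ subset
of a Polish space, and let $h_n$ be homeomorphisms of that space tending
pointwise to the identity. Then $f(h_nz)\to f(z)$ for almost all $z.$}
\smallskip

Indeed, for almost all $z$ the points $z,h_1z,h_2z,\dots$ all lie in the
subset.

\begin{Th} \label{Theta}
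For every $\Phi\in\Aut Q$ there are an automorphism $\theta$ of $\cU$ and a
map $v:V_\N\to\cI$ such that

{\em (a)} $\theta(q\cdot u)=\Phi(q)\cdot\theta(u)$ for all $q\in Q$ and
$u\in\cU;$

{\em (b)} $\theta[g_n]=[v(g_n)]$ for every central sequence $(g_n)$ in
$V_\N.$
\end{Th}

\begin{proof}
By Theorem \ref{Analytic} and the Jankov--von Neumann theorem
\cite[18.1]{Ke}, there is a Baire measurable map $\f:A\to A$ with
$[\f(\a)]=\Phi[\a].$ It is continuous on a dense $G_\delta$ set. For
$a\in\cI$ and $\a,\g\in A$ put
$$
w(a,\a)=\f(a\a)\f(\a)\inv,\qquad k(\a,\g)=\f(\a)\f(\a\inv\g)\f(\g)\inv .
$$
These maps take values in $\cI.$ They are Baire measurable on $(\cI,d)\times A$
and $A\times A,$ since preimages of meagre sets under multiplication are
meagre. By Proposition \ref{Facts} (iii), $(*)$ applies to them with the metric
$d.$ Directly from the definitions,
\begin{align}
w(ab,\a)&=w(a,b\a)\,w(b,\a), \label{Cocycle}\\
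k(a\a,a\g)&=w(a,\a)\,k(\a,\g)\,w(a,\g)\inv . \label{Base}
\end{align}

{\it Construction of $\theta.$} Let $(a_n)$ and $(b_n)$ be central. By $(*)$
for $\f,$ the sequence $w(a_n,\g)$ is central for almost all $\g.$ By
(\ref{Base}),
$$
w(a_n,b_n\a)=k(a_nb_n\a,a_n\g)\,w(a_n,\g)\,k(b_n\a,\g)\inv .
$$
For almost all $(\a,\g)$ both values of $k$ here tend to $k(\a,\g),$ which
asymptotically commutes with $w(a_n,\g).$ Hence
\begin{equation} \label{Const}
[w(a_n,b_n\a)]=[w(a_n,\g)]\quad\text{for almost all }(\a,\g).
\end{equation}
Taking $b_n=\id,$ we see that $[w(a_n,\g)]$ has the same value for almost all
$\g.$ Call this value $\theta(a_n).$ By (\ref{Cocycle}) and (\ref{Const}),
$\theta(a_nb_n)=\theta(a_n)\theta(b_n).$

If $d(a_n,\id)\to0,$ then $(*)$ for $w$ shows that
$$
w(a_n,b\a)=w(a_nb,\a)\,w(b,\a)\inv
$$
tends to $\id$ in the metric $d$ for almost all $(b,\a).$ So $\theta(a_n)=1,$
and $\theta$ is an endomorphism of $\cU.$

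{\it Proof of} (b). The group $V_\N$ is countable. So there is an $\a_0$ such
that, for almost all $\g,$ all pairs $(g\a_0,g\g)$ with $g\in V_\N$ lie in a
fixed dense $G_\delta$ set on which $k$ is continuous. For every central
sequence $(g_n)$ in $V_\N,$ the argument above then gives
$[w(g_n,\a_0)]=[w(g_n,\g)]$ for almost all $\g.$ Put $v(g)=w(g,\a_0).$

{\it Proof of} (a). Fix $\g\in A$ and put
$c(\a)=\f(\g\a)\f(\a)\inv\f(\g)\inv\in\cI.$ Then
$$
w(\g a_n\g\inv,\g\a)=c(a_n\a)\cdot\f(\g)\,w(a_n,\a)\,\f(\g)\inv\cdot c(\a)\inv .
$$
For almost all $\a$ we have $c(a_n\a)\to c(\a),$ and the middle factor is a
central sequence representing $\Phi[\g]\cdot\theta[a_n].$

{\it Bijectivity.} Let $\f',w',\theta'$ be constructed in the same way from
$\Phi\inv.$ Put
$$
e(\a,\g)=\f'(\f(\a)\g)\,\f'(\g)\inv\a\inv\in\cI .
$$
This map is Baire measurable, because preimages of meagre sets under
$(\a,\g)\mapsto\f(\a)\g$ are meagre. With $w_n=w(a_n,\a),$ we have
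$$
e(a_n\a,\g)\,a_n=w'(w_n,\f(\a)\g)\,e(\a,\g).
$$
For almost all $\a,$ and then for almost all $\g,$ the sequence
$w'(w_n,\f(\a)\g)$ represents $\theta'\theta[a_n],$ while
$e(a_n\a,\g)\to e(\a,\g).$ So $\theta'\theta[a_n]=[a_n].$ By symmetry,
$\theta\theta'$ is the identity too.
\end{proof}

Although $\theta$ is only defined modulo scalars, it detects
anticommutation.

\begin{Lem} \label{Anticommute}
The elements $\theta[\Ad X_n]$ and $\theta[\Ad Z_n]$ are represented by
anticommuting symmetries of $R_\omega.$
\end{Lem}

\begin{proof}
They are commuting involutions of $\cU,$ so they are represented by
symmetries $x,z$ with $xz=\pm zx.$ Suppose that the sign is $+.$ The unitary
$(1+\sqrt{-1}z)/\sqrt2$ commutes with $x,$ and its square is $\sqrt{-1}z.$
Let $X,Z\in R_\omega$ be the classes of $(X_n),(Z_n).$ Applying $\theta\inv,$
we get a unitary $c\in R_\omega$ such that $c^2$ is a multiple of $Z$ and
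$cXc^*$ is a multiple of $X.$ Then $cXc^*=\pm X,$ so $c^2$ commutes with $X.$
But $Z$ does not.
\end{proof}

\section{Stabilizing a tensor factor}

\begin{Prop} \label{Local}
Let $\Phi\in\Aut Q,$ and let $T$ be a moiety. Then on $H_T$ the automorphism
$\Phi$ agrees with conjugation by an element of $\Out^\pm R.$
\end{Prop}

\begin{proof}
It suffices to prove this for one moiety. Indeed, if $\Phi$ is conjugation by
$\kappa$ on $H_T$ and $\s\in\Sym\N,$ then it is conjugation by
$\Phi(\s)\kappa\s\inv$ on $H_{\s(T)}.$ We may also compose $\Phi$ with inner
automorphisms of $Q.$

Take $\theta$ and $v$ from Theorem \ref{Theta}, and put
$$
\eps_n=\sup\{d(v(gh),v(g)v(h)):g,h\in V_{[n,\infty)}\}.
$$
These numbers decrease to $0.$ Otherwise we could choose a bad pair $g_n,h_n$
for each $n,$ contradicting (b) and the multiplicativity of $\theta.$ In
particular $v(\id)=\id.$ Choose $m_k$ with $\eps_{m_k}<2^{-k}.$

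By Lemma \ref{Anticommute} we can apply Lemma \ref{Pairs} to suitable
unitaries $x_n,z_n$ implementing $v(\Ad X_n),v(\Ad Z_n).$ Let $S=\{s_k\}$ and
$\b$ be the result. Write an element $g\in V_{S\cap[s_k,\infty)}$ as a product
of distinct generators $\Ad X_{s_j},\Ad Z_{s_j},$ in the order of increasing
$j,$ and split off the factors one at a time from the left. Each $j$
contributes at most $2\eps_{s_j}$ from the splitting and at most $2^{-j}$ from
Lemma \ref{Pairs}. Thus
$$
d(v(g),\b g\b\inv)\le3\sum_{j\ge k}2^{-j}.
$$
Let $\cV\le\cU$ consist of the classes of central sequences in $V_S.$ Such a
sequence lies in $V_{S\cap[s_k,\infty)}$ for $\omega$-most indices, for every
$k.$ So $\theta$ agrees with $[\b]$ on $\cV.$ After composing $\Phi$ and
$\theta$ with $[\b]\inv,$ we may assume that
$$
\theta\text{ fixes }\cV\text{ pointwise};
$$
property (a) is unaffected.

\begin{Claim}
$\Phi$ preserves $H_S.$ If $q\in H_S$ preserves $\cV,$ then
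$\Phi(q)\in qP_S.$
\end{Claim}

\begin{proof}
By Lemma \ref{Tail}, the pointwise stabilizer of $\cV$ in $Q$ is
$P_S\times H_{S^c}.$ By (a), it is preserved by $\Phi.$ The subgroup generated
by its squares is $H_{S^c},$ since $P_S$ has exponent two and $H_{S^c}$ is
simple and non-abelian. So $\Phi$ preserves $H_{S^c},$ and hence also its
centralizer $H_S.$ If $q\in H_S$ preserves $\cV,$ then
$\Phi(q)\cdot u=\theta(q\cdot u)=q\cdot u$ for $u\in\cV.$ Therefore
$q\inv\Phi(q)\in(P_S\times H_{S^c})\cap H_S=P_S.$
\end{proof}

Let $\rho_0$ be the automorphism of $M_2(\mathbf C)$ that cyclically permutes
the three Pauli matrices, and let $\rho=[\rho_0^{\otimes S}]\in H_S.$ Both
$\rho$ and $\Sym S$ preserve $\cV$ and normalize $P_S,$ and $\rho$ commutes
with $\Sym S.$ Write $P_S$ additively. As an operator on it, $\rho$ satisfies
$1+\rho+\rho^2=0,$ so $1+\rho$ is invertible.

By the Claim, $\Phi(\rho)=p\rho$ with $p\in P_S.$ This is the conjugate of
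$\rho$ by $(1+\rho)\inv p\in P_S.$ After undoing this conjugation we have
$\Phi(\rho)=\rho,$ and still $\Phi(\s)=p_\s\s$ with $p_\s\in P_S$ for all
$\s\in\Sym S.$ Now $p_\s$ commutes with $\rho,$ and so it is trivial.

Thus $\Phi$ restricts to an automorphism of $H_S=\Out R_S$ that fixes $\Sym S$
pointwise. By Proposition \ref{FixingSym}, applied to $R_S,$ there is a moiety
$S_0$ of $S$ such that $\Phi$ agrees on $H_{S_0}$ with conjugation by some
$\kappa\in\Out^\pm R_S.$ Extend $\kappa$ to $R$ by tensoring it with the
identity of $R_{S^c},$ or with entrywise complex conjugation, according to its
type.
\end{proof}

\section{Stabilizing the whole group}

We shall need the following result of Ozawa and Popa.

\begin{Th} \label{OP} {\em \cite[Prop. 12]{OP}}
Let $M=M_1\otimes M_2$ and $N\subseteq M$ be {\em II}$_1$ factors, with
$N'\cap M$ a factor. Suppose that $\|E_{M_1}(u)\|_2\ge c>0$ for all unitaries
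$u\in N.$ Then there are $t>0,$ a decomposition $M=M_1^t\otimes M_2^{1/t}$ and
a unitary $w\in M$ such that $wNw^*\subseteq M_1^t.$
\end{Th}

\noindent (The hypothesis in \cite{OP} is that, for some
$x\in M_1\otimes K(L^2M_2),$ the weakly closed convex hull of the $uxu^*$
contains a non-zero element of $N'.$ Take for $x$ the Jones projection $e$ of
$M_1.$ The element $y$ of least $L^2(\Tr)$-norm in the hull commutes with $N,$
and $\Tr(ey)\ge c^2.$)

\begin{Lem} \label{Normalizer}
Let $T$ be a moiety, and let $[\b]\in Q$ normalize $H_T.$ Then some element of
$\wQ$ centralizes $H_{T^c}$ and acts on $H_T$ in the same way as $[\b].$
\end{Lem}

\begin{proof}
Let $E_T$ be the trace-preserving expectation onto $R_T.$ We first show that
for some $n$
\begin{equation} \label{Near}
\|\b(u)-E_T\b(u)\|_2\le1/2\quad\text{for all unitaries }u\in R_{T\cap[n,\infty)}.
\end{equation}
If not, there are unitaries $x_n\in\b(R_T)$ that asymptotically commute with
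$R$ and satisfy $\|x_n-E_Tx_n\|_2>1/2.$ After passing to a subsequence,
$\|x_n-y_n\|_2\to0$ for some $y_n\in R_{J_n},$ where the $J_n$ are disjoint
finite intervals. The element $E_Ty_n$ is the average of $gy_ng^*$ over the
finite group $\cP_{J_n\setminus T}.$ So for large $n$ this group contains a
$g_n$ with $\|g_ny_ng_n^*-y_n\|_2>1/3.$ Then $\g=\bigotimes_n\Ad g_n$ satisfies
$\liminf\|\g(x_n)-x_n\|_2\ge1/3.$

On the other hand, $[\b]$ normalizes the centralizer $H_{T^c}$ of $H_T.$ So
$[\g]\in[\b]H_{T^c}[\b]\inv,$ and $\g$ agrees on $\b(R_T)$ with an inner
automorphism. Hence $\|\g(x_n)-x_n\|_2\to0.$ This contradiction proves
(\ref{Near}).

Put $T'=T\cap[n,\infty)$ and $N=\b(R_{T'}).$ By Theorem \ref{OP}, after an inner
perturbation of $\b$ we have $N\subseteq R_T^t$ for a decomposition
$R=R_T^t\otimes R_{T^c}^{1/t}.$ As $N$ is a tensor factor of $R,$ the splitting
theorem of Ge and Kadison \cite{GK} gives $R_T^t=N\otimes D,$ with $D$ a factor.
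Modulo inner automorphisms, the automorphisms of $R_T^t$ give the group $H_T,$
and those of $N$ give $[\b]H_{T'}[\b]\inv=H_T.$ Thus $\Out D$ embeds in the centre
of $H_T,$ and is trivial. A subfactor of $R$ is either a matrix algebra or
isomorphic to $R$ \cite{Co76}. So $D$ is a matrix algebra, and we can absorb it in
the second factor by changing $t.$

Now write $R^\infty=M_1\otimes M_2,$ where $M_1=R_T^\infty$ and
$M_2=R_{T^c}^\infty.$ Each of the decompositions $R_{T'}\otimes R_{\N\setminus T'}$
and $N\otimes(N'\cap R)$ identifies $R,$ up to unitary conjugacy, with a corner of
the form $p_1M_1p_1\otimes p_2M_2p_2.$ The automorphism $\b$ takes the first
decomposition to the second. An isomorphism between finite corners of $M_j$
extends to an automorphism of $M_j.$ Hence $[\b]=[\b_1\otimes\b_2]$ in $\wQ$ for
some $\b_j\in\Aut M_j.$ The element $[\b_1\otimes\id]$ is as required.
\end{proof}

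\begin{Th} \label{Main}
Let $R$ be the hyperfinite {\em II}$_1$ factor. Every automorphism of the abstract
group $\Out R$ is conjugation by a unique element of $\Out^\pm R^\infty.$
Consequently
$$
\Out(\Out R)\cong\R_+^*\times\Z/2 .
$$
\end{Th}

\begin{proof}
Uniqueness is Proposition \ref{Centralizer} (ii). Let $\Phi\in\Aut Q.$ We compose
$\Phi$ with conjugations by elements of $\wQ$ until it becomes trivial.

By Proposition \ref{Local}, we may assume that $\Phi$ fixes $H_{12}$ pointwise.
Then it preserves the centralizer $H_3$ of $H_{12}.$ By the same proposition,
$\Phi$ is conjugation on $H_{23}$ by some $\b\in\Out^\pm R.$ This element
centralizes $H_2,$ so it is linear by Proposition \ref{Centralizer} (i), and it
normalizes $H_3.$ By Lemma \ref{Normalizer}, some element of $\wQ$ centralizes
$H_{12}$ and acts on $H_3$ as $\Phi$ does. Composing with its inverse, we may
assume that $\Phi$ fixes both $H_{12}$ and $H_3$ pointwise.

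Apply Proposition \ref{Local} once more, and let $\b'$ implement the new $\Phi$ on
$H_{23}.$ Since $\b'$ centralizes $H_3,$ it lies in
$H_{12}=\Out R_{N_1\cup N_2}.$ Since it also centralizes $H_2,$ Proposition
\ref{Centralizer} (i), applied to $R_{N_1\cup N_2},$ shows that $\b'\in H_1.$ So
$\Phi$ fixes $H_{23}$ pointwise, and it is trivial by Proposition
\ref{Generation}. The last assertion follows from (\ref{Exact}).
\end{proof}

Recall that a group is {\it complete} if it has trivial centre and no outer
automorphisms.

\begin{Cor}
If $\Out R\le L\le\Out^\pm R^\infty,$ then $\Aut L=\Out^\pm R^\infty,$ acting by
conjugation. In particular, the group $\Out^\pm R^\infty$ is complete, the
automorphism tower of $\Out R$ terminates after one step, and
$\Out(\Out R^\infty)\cong\Z/2.$
\end{Cor}

\begin{proof}
The quotient $\wQ/Q$ is abelian and $Q$ is perfect. So $L$ is normal in $\wQ,$ and
$Q=[L,L].$ By Theorem \ref{Main}, an automorphism $\Phi$ of $L$ fixes $Q$
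pointwise after composition with a unique conjugation from $\wQ.$ Then
$l\inv\Phi(l)$ centralizes $Q$ for every $l\in L,$ and is trivial by Proposition
\ref{Centralizer} (ii).
\end{proof}

\end{document}
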